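\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\II{I\!I}
\def\Cov{{\rm Cov}}
\def\Ciid{{\rm Cov}^{\rm iid}}
\def\Ccg{{\rm Cov}^{\rm CG}}
\def\calB{{\mathcal B}}
\def\calP{{\mathcal P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Exclusion Sensitivity by Comparison of Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Broman, Garban and Steif proved that Boolean functions with a small sum of
squared influences are sensitive to the exclusion process on the complete
graph, and that for monotone functions this process and ordinary noise give the
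same notions of sensitivity and of stability. We derive these results from one
explicit inequality. Its proof takes about a page and needs no coupling: we
subtract the two generators and integrate in time.

The same subtraction gives a short proof of their theorem on critical
percolation under medium-range dynamics, starting from the known result for
ordinary noise. This proof reaches the sharp time scale and also applies to the
nearest-neighbor dynamics, a case which they left as a conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s.intro}

Noise sensitivity, a notion due to Benjamini, Kalai and Schramm \cite{BKS},
concerns the following experiment. Let $V$ be a finite set and let
$f:\{-1,1\}^V\to\{-1,1\}$ be a \emph{Boolean function}. Choose $\omega_0$
uniformly from $\{-1,1\}^V$, resample the bits independently at rate 1, and let
$\omega_t$ be the configuration at time $t$. One asks about the size of
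\[
\Ciid_t(f):=\Cov\bigl(f(\omega_0),f(\omega_t)\bigr).
\]

Broman, Garban and Steif \cite{BGS} asked the same question for a conservative
dynamics. In the \emph{exclusion process} $\{\eta_t\}$ with rates $c_{ij}\ge0$,
each unordered pair $\{i,j\}$ exchanges its two values at rate $c_{ij}$. The
initial configuration $\eta_0$ will always be uniform. The \emph{complete graph}
process has $c_{ij}=1/|V|$ for all pairs, and for this process we write
\[
\Ccg_t(f):=\Cov\bigl(f(\eta_0),f(\eta_t)\bigr).
\]
By reversibility, all these covariances are nonnegative and nonincreasing in $t$.

\begin{definition}\label{d.main}
A sequence $f_n:\{-1,1\}^{V_n}\to\{-1,1\}$ is called noise sensitive (NS) if
$\Ciid_t(f_n)\to0$ for every $t>0$, and noise stable (NStable) if
\[
\lim_{t\to0}\sup_n\P\bigl(f_n(\omega_0)\ne f_n(\omega_t)\bigr)=0.
\]
With the complete graph process in place of $\{\omega_t\}$, these properties are
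called complete graph exclusion sensitivity (CGXS) and stability (CGXStable).
\end{definition}

A bit is \emph{pivotal} if flipping it changes $f$. Let $\calP$ be the set of
pivotal bits of a uniform configuration. The \emph{influence} of $i$ is
$I_i(f):=\P(i\in\calP)$, and we put
\[
I(f):=\sum_iI_i(f),\qquad \II(f):=\sum_iI_i(f)^2.
\]
It is shown in \cite{BKS} that $\II(f_n)\to0$ implies NS. Our first aim is a
simple proof of the following stronger statement, which is the main general
result of \cite{BGS}.

\begin{theorem}[{\cite[Theorem 1.14]{BGS}}]\label{t.main}
Every sequence of Boolean functions with $\II(f_n)\to0$ is CGXS.
\end{theorem}

For \emph{monotone} functions, that is, functions which are nondecreasing in each
bit, the two dynamics lead to the same notions.

\begin{theorem}[{\cite[Theorems 1.12, 1.16, Corollary 1.15]{BGS}}]\label{t.mono}
A sequence of monotone Boolean functions is NS if and only if it is CGXS. It is
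NStable if and only if it is CGXStable.
\end{theorem}

The proof of Theorem \ref{t.main} in \cite{BGS} builds a coupling of three
configurations, shows by two concentration estimates that $\omega_t$ and
$\eta_t$ differ in $O(\sqrt{|V|})$ places, joins them by a random path in the
cube, bounds the chance that $f$ changes along this path, and then quotes
\cite{BKS}. Theorem \ref{t.mono} requires in addition a second coupling and an
eigenvalue argument. Forsstr\"om \cite{F1} gave another proof of Theorem
\ref{t.main}, using hypercontractivity on slices of the cube, under the stronger
hypothesis $\II(f_n)\le|V_n|^{-\delta}$. We will deduce both theorems from the
next inequality.

\begin{theorem}\label{t.compare}
For every Boolean function $f$ on $\{-1,1\}^V$ and every $t\ge0$,
\begin{equation}\label{e.compare}
0\le\Ccg_t(f)-\Ciid_t(f)\le2\arccos(e^{-t})\frac{I(f)}{\sqrt{|V|}}
\le2\arccos(e^{-t})\sqrt{\II(f)}.
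\end{equation}
\end{theorem}

\noindent{\bf Remarks:} 1. The idea that the two dynamics can be compared at the
price $I(f)/\sqrt{|V|}$ comes from \cite[Lemma 6.1]{BGS}. What changes here is
the way the comparison is made.\\
2. The right side is at most $\pi\sqrt{\II(f)}$ for all $t$. So when
$\II(f_n)\to0$, the two dynamics decorrelate $f_n$ along exactly the same
sequences of times. This is \cite[Corollary 1.17]{BGS}.\\
3. We do not assume the theorem of \cite{BKS}, but reproduce a known short proof
of it. The only result quoted in the proofs of Theorems
\ref{t.main}--\ref{t.compare} is hypercontractivity on the cube.

\medskip
The second subject of \cite{BGS} is critical site percolation on the triangular
lattice $\T$. Fix $a,b>0$. Let $f_n=1$ if $[0,an]\times[0,bn]$ has an open
left-right crossing, and $f_n=-1$ otherwise. Two exclusion processes on all of
$\T$ are considered. In the \emph{medium-range} dynamics with exponent
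$\alpha>0$, every pair at distance at most $n^\alpha$ has rate $n^{-2\alpha}$.
In the \emph{nearest-neighbor} dynamics, every edge has rate $1/6$.

Let $\alpha_4(n)$ be the four-arm probability (see Section \ref{s.perc}) and put
$M_n:=n^2\alpha_4(n)$. By \cite{SW}, $M_n=n^{3/4+o(1)}$. For ordinary noise,
Garban, Pete and Schramm proved the following; see also \cite{TV}.

\begin{theorem}[{\cite[Corollaries 1.2 and 8.1]{GPS}}]\label{t.gps}
If $u_nM_n\to\infty$, then the crossing functions satisfy $\Ciid_{u_n}(f_n)\to0$.
\end{theorem}

We will transfer this statement to the exclusion process.

\begin{theorem}\label{t.perc}
Consider the medium-range dynamics with any $\alpha>0$, or the nearest-neighbor
dynamics. If $t_nM_n\to\infty$, then the crossing functions satisfy
\[
\lim_{n\to\infty}\Cov\bigl(f_n(\eta_0),f_n(\eta_{t_n})\bigr)=0.
\]
\end{theorem}

\noindent{\bf Remarks:} 1. The medium-range case with $t_n$ constant is
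\cite[Theorem 1.20]{BGS}. The proof there also relies on \cite{GPS}, and combines
the geometry of the spectral sample with a comparison to independent random
walks, moment bounds of all orders and a two-scale argument. Our inputs from
percolation are Theorem \ref{t.gps} and standard arm estimates, which we apply to
one and two pivotal sites.\\
2. The nearest-neighbor case is \cite[Conjecture 9.1]{BGS}, and we know of no
earlier proof. The closest later work is by Garban and Vanneuville \cite{GV},
who developed the spectral method for long-range rates. Their Remark 1.8
announces work on the scaling limit for general rates.

\medskip
Section \ref{s.gen} computes the difference of the two generators. Theorems
\ref{t.compare}, \ref{t.main} and \ref{t.mono} are proved, in this order, in
Section \ref{s.cg}. Section \ref{s.perc} is devoted to Theorem \ref{t.perc}, and
Section \ref{s.disc} discusses the sharpness and the limits of the method.

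\section{Fourier-Walsh decomposition and the two generators}\label{s.gen}

Expectations, norms and the inner product $\langle f,g\rangle:=\E[fg]$ refer to
a uniform $x\in\{-1,1\}^V$. For symmetric operators, $A\le A'$ means that
$A'-A$ is positive semidefinite. Every real function has an orthonormal
expansion $f=\sum_S\hat f(S)\chi_S$, where $\chi_S(x):=\prod_{i\in S}x_i$. Let
\[
\partial_if(x):=\frac{f(x^{i\to1})-f(x^{i\to-1})}2,\qquad
s_f(x):=\sum_i|\partial_if(x)|,
\]
where $x^{i\to\pm1}$ is $x$ with its $i$th bit set to $\pm1$. Note that
$\partial_if$ does not depend on $x_i$. If $f$ is Boolean, then $|\partial_if|$
is the indicator of $i\in\calP$, so $s_f=|\calP|$ and $\E[s_f]=I(f)$.

Let $\tau_{ij}f$ be $f$ with the variables $x_i$ and $x_j$ interchanged, and set
\[
N:=\sum_ix_i\partial_i,\qquad L:=\frac1{|V|}\sum_{\{i,j\}}(1-\tau_{ij}).
\]
Both operators are symmetric and nonnegative. The Markov semigroups of
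$\{\omega_t\}$ and of the complete graph process are $P_t:=e^{-tN}$ and
$Q_t:=e^{-tL}$. Since $N\chi_S=|S|\chi_S$, the operator $N$ commutes with each
$\tau_{ij}$, and hence with $L$. Also
$\langle f,Ng\rangle=\sum_i\E[\partial_if\,\partial_ig]$.

The spectrum of $L$ is classical \cite{DS}, and was applied to exclusion
sensitivity in \cite{F2}. We need only the following direct computation.

\begin{lemma}\label{l.gen}
We have $L\le N$, and for all real functions $f$ and $g$,
\begin{equation}\label{e.gen}
|\langle f,(N-L)g\rangle|\le\frac2{|V|}\,\E[s_fs_g].
\end{equation}
\end{lemma}

\begin{proof}
Fix $i\ne j$. Write $f=a_0+a_1x_i+a_2x_j+a_3x_ix_j$, where the $a_k$ are
functions of the other bits, and put $Df:=a_1-a_2$. Then
$f-\tau_{ij}f=(x_i-x_j)Df$, and $Df=\partial_if-\partial_jf$ on the event
$\{x_i=x_j\}$. As $1+x_ix_j$ is twice the indicator of this event,
\begin{align}
\langle f,(1-\tau_{ij})g\rangle
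&=\tfrac12\langle f-\tau_{ij}f,\,g-\tau_{ij}g\rangle=\E[Df\,Dg]\nonumber\\
&=\E\bigl[(1+x_ix_j)(\partial_if-\partial_jf)(\partial_ig-\partial_jg)\bigr].
\label{e.pair}
\end{align}
Expand the product, note that $\E[x_ix_j\,\partial_if\,\partial_ig]=0$, and sum
over unordered pairs. This gives
\[
|V|\langle f,Lg\rangle=(|V|-1)\langle f,Ng\rangle
-\sum_{i\ne j}\E[(1+x_ix_j)\,\partial_if\,\partial_jg],
\]
where the last sum is over ordered pairs. Equivalently,
\begin{equation}\label{e.identity}
|V|\langle f,(N-L)g\rangle
=\sum_{i,j}\E\bigl[(1+x_ix_j-1_{i=j})\,\partial_if\,\partial_jg\bigr].
\end{equation}
The coefficients lie in $[0,2]$, which proves \eqref{e.gen}. For $g=f$ the right
side of \eqref{e.identity} is
$\|\sum_i\partial_if\|_2^2+\langle f,(N^2-N)f\rangle$. This is nonnegative
because $N$ has integer eigenvalues.
\end{proof}

\section[Small influences imply CGXS]{$\II(f_n)\to0$ implies CGXS, and the monotone case}\label{s.cg}

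We begin with the standard fact that noise smooths bounded functions. The
formula for the derivative in its proof is the one exploited in \cite{IHV}.

\begin{lemma}\label{l.smooth}
If $|g|\le1$ and $u>0$, then $s_{P_ug}(x)\le\sqrt{|V|/(e^{2u}-1)}$ for every $x$.
\end{lemma}

\begin{proof}
Fix $x$ and let $\rho:=e^{-u}$. We have
$P_ug(x)=\sum_yg(y)\prod_i\frac{1+\rho x_iy_i}2$, and $\partial_i$ replaces the
$i$th factor by $\rho y_i/2$. So if $Y$ has the law of $\omega_u$ given
$\omega_0=x$, then
\[
\partial_iP_ug(x)=\E[g(Y)Z_i],\qquad Z_i:=\frac{\rho Y_i}{1+\rho x_iY_i}.
\]
The $Z_i$ are independent, with mean 0 and variance
$\rho^2/(1-\rho^2)=1/(e^{2u}-1)$. For suitable signs $\sigma_i$ we have
$s_{P_ug}(x)=\E[g(Y)\sum_i\sigma_iZ_i]$. Now apply Cauchy--Schwarz.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t.compare}]
The difference of the covariances is $\langle f,(Q_t-P_t)f\rangle$. It is
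nonnegative, because $L\le N$ and the two operators commute. Differentiating
$P_uQ_{t-u}$ in $u$ gives
\[
Q_t-P_t=\int_0^t(N-L)P_uQ_{t-u}\,du.
\]
Since $|Q_{t-u}f|\le1$, Lemmas \ref{l.gen} and \ref{l.smooth} yield
\[
\langle f,(Q_t-P_t)f\rangle
\le\frac{2\,\E[s_f]}{\sqrt{|V|}}\int_0^t\frac{du}{\sqrt{e^{2u}-1}}
=\frac{2I(f)}{\sqrt{|V|}}\arccos(e^{-t}).
\]
The last inequality in \eqref{e.compare} is Cauchy--Schwarz.
\end{proof}

Next comes the theorem of \cite{BKS}, in a quantitative form of the type first
obtained by Keller and Kindler \cite{KK}. The argument is van Handel's \cite{R},
and uses martingale differences in the manner of Falik and Samorodnitsky
\cite{FS}; see also \cite{AHT}. It rests on the Bonami--Beckner
hypercontractive inequality $\|P_ug\|_2\le\|g\|_{1+e^{-2u}}$, valid for all real
$g$ and all $u\ge0$ \cite[Chapter 9]{O}.

\begin{lemma}\label{l.bks}
For Boolean $f$ and $t>0$, we have $\Ciid_t(f)\le\II(f)^{\tanh(t/2)}$.
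\end{lemma}

\begin{proof}
Order $V$ and let
\[
d_i:=\sum_{S:\,\max S=i}\hat f(S)\chi_S=x_i\,\E[\partial_if\mid x_j,\ j<i].
\]
Then $\|d_i\|_1\le I_i(f)$ and $\sum_i\|d_i\|_2^2\le1$. Put $p:=1+e^{-t}$ and
$\theta:=\tanh(t/2)$, so that $1/p=\theta+(1-\theta)/2$. Orthogonality,
hypercontractivity and two applications of H\"older's inequality give
\[
\Ciid_t(f)=\sum_i\|P_{t/2}d_i\|_2^2\le\sum_i\|d_i\|_p^2
\le\sum_i\|d_i\|_1^{2\theta}\|d_i\|_2^{2-2\theta}\le\II(f)^\theta.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t.main}]
By Theorem \ref{t.compare} and Lemma \ref{l.bks}, for every $t>0$,
\[
0\le\Ccg_t(f_n)\le\II(f_n)^{\tanh(t/2)}+\pi\sqrt{\II(f_n)}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t.mono}]
For monotone $f$ we have $I_i(f)=\E[\partial_if]=\hat f(\{i\})$. Hence
$\II(f)\le1$ and $\II(f)\le e^t\,\Ciid_t(f)$. By the second inequality and
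Theorem \ref{t.main}, NS implies CGXS. The converse follows from the lower bound
in \eqref{e.compare}. Finally, \eqref{e.compare} and $\II(f)\le1$ give
\[
0\le\P\bigl(f(\omega_0)\ne f(\omega_t)\bigr)-\P\bigl(f(\eta_0)\ne f(\eta_t)\bigr)
\le\arccos(e^{-t}).
\]
The right side does not depend on $f$ and tends to 0 with $t$, so the two kinds
of stability agree.
\end{proof}

\section{Medium-range and nearest-neighbor dynamics for percolation}\label{s.perc}

We pass from ordinary noise to a local dynamics through an intermediate process,
which runs the complete graph dynamics separately in each block of a partition.
Blocks are suggested in \cite[Section 9.2]{BGS}, where a coupling argument
limited to $\alpha>3/4$ is sketched. Inequalities between generators were used in
\cite{F2} to show that adding edges preserves exclusion sensitivity.

For a partition $\calB$ of a finite set $V$ and a Boolean function $f$, let
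\[
L_\calB:=\sum_{B\in\calB}\frac1{|B|}\sum_{\{i,j\}\subseteq B}(1-\tau_{ij}),
\qquad
\Delta_\calB(f):=\sum_{B\in\calB}\frac{\E[|\calP\cap B|^2]}{|B|}.
\]

\begin{proposition}\label{p.transfer}
Let $\{\eta_t\}$ be an exclusion process on $V$ and put
$H:=\sum_{\{i,j\}}c_{ij}(1-\tau_{ij})$. If $L_\calB\le KH$ with $K>0$, then for
all Boolean $f$ and all $t,u>0$,
\begin{equation}\label{e.transfer}
\Cov\bigl(f(\eta_0),f(\eta_t)\bigr)
\le\sqrt{\Ciid_{2u}(f)}+\sqrt{2u\Delta_\calB(f)}+\sqrt{uK/t}.
\end{equation}
\end{proposition}

\begin{proof}
Put $h:=f-\E[f]$ and $g:=e^{-tH}h$. Both have norm at most 1, and the covariance
is $\langle h,g\rangle$. Apply Lemma \ref{l.gen} in each block with the other bits
frozen, average over those bits, and sum over the blocks. This gives
\[
0\le L_\calB\le N,\qquad\langle h,(N-L_\calB)h\rangle\le2\Delta_\calB(f).
\]
Writing the identity as $e^{-uN}+(e^{-uL_\calB}-e^{-uN})+(1-e^{-uL_\calB})$, we get
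\[
\langle h,g\rangle\le\|e^{-uN}h\|_2+\|(e^{-uL_\calB}-e^{-uN})h\|_2
+\|(1-e^{-uL_\calB})g\|_2.
\]
The square of the first term is $\Ciid_{2u}(f)$. For the other two, diagonalize
the commuting operators $N$ and $L_\calB$ simultaneously and use
$(e^{-\lambda}-e^{-\mu})^2\le\mu-\lambda$ for $0\le\lambda\le\mu$:
\begin{align*}
\|(e^{-uL_\calB}-e^{-uN})h\|_2^2&\le u\langle h,(N-L_\calB)h\rangle\le2u\Delta_\calB(f),\\
\|(1-e^{-uL_\calB})g\|_2^2&\le u\langle g,L_\calB g\rangle
\le uK\langle h,He^{-2tH}h\rangle\le uK/t.
\end{align*}
The last step uses $\lambda e^{-2t\lambda}\le1/t$ for $\lambda\ge0$.
\end{proof}

To apply this to crossings, we need to know that pivotal sites are sparse in
large blocks. As in \cite{GPS}, we view sites as hexagons and crossings as
continuous paths. Using instead only the sites inside the rectangle changes $f_n$
with probability $o(1)$, by the RSW theorem, and so does not affect Theorem
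\ref{t.perc}.

Let $\alpha_4(r,R)$ be the probability that four arms of alternating colors cross
an annulus with radii $\max(r,10)$ and $R$. We set it equal to 1 if the annulus is
empty, and write $\alpha_4(R):=\alpha_4(0,R)$. The following estimates, in which
$1\le r\le R$, are standard; see \cite{N} and \cite{GS}. Constants $c,C>0$ may
depend on $a$ and $b$.
\begin{itemize}
\item[(A1)] $\alpha_4(r)\,\alpha_4(r,R)\le C\alpha_4(R)$.
\item[(A2)] $r^2\alpha_4(r)\le CR^2\alpha_4(R)$, and $\alpha_4(R)\to0$ as $R\to\infty$.
\item[(A3)] A half-annulus with radii $r$ and $R$ is crossed by two arms of
opposite colors with probability at most $Cr/R$, and by three alternating arms
with probability at most $C(r/R)^2$.
\end{itemize}
Let $\calB_\ell$ be the tiling of $\T$ by lattice rhombi of $\ell\times\ell$
sites. The next lemma is the usual first and second moment calculation for
pivotal sites.

\begin{lemma}\label{l.sparse}
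If $\ell_n\to\infty$, then $\Delta_{\calB_{\ell_n}}(f_n)=o(M_n)$.
\end{lemma}

\begin{proof}
The quantity in question is $\ell_n^{-2}\sum\P(i,j\in\calP)$, summed over ordered
pairs in a common block. Fix a small $\delta>0$ and let $n$ be large. Among the
sites on which $f_n$ depends, call those within distance $2\delta n$ of the
boundary \emph{outer} and the others \emph{inner}. Recall that a pivotal site is
joined to the four sides of the rectangle by arms of alternating colors.

Let $i,j$ be inner and put $d:=\min(\|i-j\|,\delta n)$. If both are pivotal, then
each has four arms to distance $d/3$, and four arms cross the annulus around $i$
with radii $2d$ and $\delta n$. These three events are independent, so by (A1)
and (A2),
\[
\P(i,j\in\calP)\le\alpha_4(d/3)^2\,\alpha_4(2d,\delta n)
\le C\delta^{-2}\alpha_4(n)\,\alpha_4(d/3).
\]
For any $m\in[1,\delta n]$, at most $Cm^2$ sites $j$ have $d<m$. Hence the inner
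pairs contribute at most
$C\delta^{-2}M_n\bigl(m^2/\ell_n^2+\alpha_4(m/3)\bigr)$. Letting $m\to\infty$
slowly, we see that this is $o(M_n)$.

The remaining pairs contribute at most $2\sum_{i\text{ outer}}I_i(f_n)$. Given a
site $i$, let $r-1$ be its distance to the boundary and $R-1$ its distance to the
nearest corner. If $i$ is pivotal, then four arms reach distance $r/2$ from $i$;
three arms cross a half-annulus with radii $2r$ and $cR$ around the nearest
boundary point; and two arms cross a half-annulus with radii $2R$ and $cn$ around
the nearest corner. By independence, (A2) and (A3),
\begin{equation}\label{e.onepoint}
I_i(f_n)\le C\alpha_4(r)\,\frac{r^2}{R^2}\,\frac Rn\le\frac{CM_n}{nR}.
\end{equation}
(If one of the annuli is empty, the corresponding factor is of order 1.) The sum
of $1/R$ over the sites with $R\le\sqrt\delta\,n$ is at most $C\sqrt\delta\,n$.
The same bound holds for the sum over the other outer sites, since there are at
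most $C\delta n^2$ of them. So the remaining pairs contribute at most
$C\sqrt\delta\,M_n$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t.perc}]
For each dynamics we choose a block size $\ell=\ell_n\to\infty$. To begin with,
we keep only the exchanges inside a finite union $V$ of blocks which covers the
rectangle, and we find $K_n$ with $L_{\calB_\ell}\le K_nH$.

For the medium-range dynamics, take $\ell=\lfloor n^\alpha/2\rfloor$. Every pair
in a block then has rate $n^{-2\alpha}$, so $K_n=9$ works for large $n$.

For the nearest-neighbor dynamics, take $\ell=\lceil(t_nM_n)^{1/4}\rceil$ and use
the classical comparison by paths \cite{DSC}. Two sites $i,j$ of a block $B$ are
joined within $B$ by a path of fewer than $2\ell$ edges, and $\tau_{ij}$ is a
product of the transpositions $\tau_e$ along this path, each used at most twice.
The $\tau_e$ are isometries, so the triangle and Cauchy--Schwarz inequalities give
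\[
\|g-\tau_{ij}g\|_2^2\le8\ell\sum_{e\text{ edge of }B}\|g-\tau_eg\|_2^2.
\]
Since $\|g-\tau g\|_2^2=2\langle g,(1-\tau)g\rangle$ for a transposition $\tau$,
and $B$ contains fewer than $\ell^4/2$ pairs, we may take $K_n=24\ell^3$.

The right side of \eqref{e.transfer} does not depend on $V$, and the inequality
passes to the dynamics on all of $\T$. Indeed, the finitely many bits which
determine $f_n(\eta_t)$, traced back to time 0, almost surely visit only finitely
many sites. Once $V$ contains these sites, the restricted process driven by the
same clocks gives the same value of $f_n(\eta_t)$.

In both cases, Lemma \ref{l.sparse} and the choice of $\ell_n$ show that
\[
\epsilon_n:=\frac{\Delta_{\calB_{\ell_n}}(f_n)+K_n/t_n}{M_n}\longrightarrow0.
\]
Take $t=t_n$ and $u=1/(M_n\sqrt{\epsilon_n})$ in \eqref{e.transfer}. The last two
terms are $O(\epsilon_n^{1/4})$, and the first tends to 0 by Theorem \ref{t.gps}.
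\end{proof}

\section{Discussion}\label{s.disc}

\subsection{Sharpness}

The dependence on $t$ in \eqref{e.compare} is correct up to a constant factor.
The majority function is unchanged by exchanges, so by the central limit theorem
the difference of its two covariances tends to $\frac2\pi\arccos(e^{-t})$ as
$|V|\to\infty$. At the same time, $I(f)/\sqrt{|V|}\to\sqrt{2/\pi}$.

The time scale in Theorem \ref{t.perc} is also correct. By \eqref{e.pair},
$\langle f,(1-\tau_{ij})f\rangle\le4(I_i(f)+I_j(f))$. In both dynamics the total
rate at a site is bounded, and summing \eqref{e.onepoint} gives $I(f_n)\le CM_n$.
Therefore
\[
\P\bigl(f_n(\eta_0)\ne f_n(\eta_t)\bigr)\le\tfrac t2\langle f_n,Hf_n\rangle\le CtM_n.
\]

\subsection{What the method leaves open}

Garban and Vanneuville \cite{GV} conjecture that the nearest-neighbor dynamics
has exceptional times with an infinite cluster. The second moment method for this
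problem needs correlation bounds for the one-arm event on the scale of its
squared probability. The additive errors in \eqref{e.transfer} do not provide
such bounds.

\end{document}
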